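\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question*}{Question}
\newtheorem*{remark*}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\mmod}{/\!\!/}
\DeclareMathOperator{\GA}{GA}
\DeclareMathOperator{\TA}{TA}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tw}{tw}
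\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The derived zeta function of a polynomial automorphism and density of the tame group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate Zakharevich's derived zeta function on an arbitrary automorphism of affine space over a finite field of odd order, and show that the answer depends only on whether the Jacobian is a square. It follows that on the points over any given finite extension every polynomial automorphism agrees with a tame one. This settles the density problem of Maubach, Willems and Rauf in odd characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

A polynomial automorphism over a field $k$ is an element of the group $\GA_n(k)$ of automorphisms of $\A^n_k$. It is \emph{elementary} if it adds to one coordinate a polynomial in the others. The elementary and linear automorphisms generate the \emph{tame} subgroup $\TA_n(k)$. For $n\leq 2$ this is the whole group, by the theorem of Jung and van der Kulk; for $n=3$ in characteristic zero it is not \cite{SU}.

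When $k=\FF_q$ an automorphism permutes each of the finite sets $\FF_{q^m}^n$. Write $\pi_m(g)$ for the permutation induced by $g$. The kernels of the $\pi_m$ define a Hausdorff topology on $\GA_n(k)$, and one can ask whether this topology sees any difference between tame automorphisms and arbitrary ones.

\begin{question*}
Is $\TA_n(\FF_q)$ dense in $\GA_n(\FF_q)$? In other words, is $\pi_m\TA_n(\FF_q)=\pi_m\GA_n(\FF_q)$ for every $m$?
\end{question*}

For $m=1$ and $q$ odd the answer is yes, because tame automorphisms already induce every permutation of $\FF_q^n$ when $n\geq 2$ \cite{Mau}. Maubach and Willems \cite{MW} took up the case of extension fields. They showed that the automorphisms of $\A^3$ which fix a variable, among them Nagata's, lie in the closure of the tame group. Maubach and Rauf \cite{MR} introduced the topology above, treated most of the other known candidates for non-tame automorphisms, and bounded the index of $\pi_m\TA_n$ in $\pi_m\GA_n$. The difficulty for $m>1$ is that tame automorphisms do not induce all permutations commuting with Frobenius. A positive answer therefore has to impose constraints on an automorphism about which nothing is known.

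The constraints turn out to be determinants. A permutation of a finite set has a single abelian invariant, its sign. A permutation commuting with a free action of $\Z/d$ has two: the parity $s_d\in\Z/2$ of the induced permutation of the orbits, and the total amount $t_d\in\Z/d$ by which the orbits are rotated. Zakharevich \cite{Z} applied this to the Frobenius orbits in $X(\bar k)$. Her derived zeta function induces a homomorphism
\[
\psi=(s_d,t_d)_{d\geq1}\colon K_1(\mathrm{Var}_k)\longrightarrow\prod_{d\geq1}\Z/2\oplus\Z/d,
\]
which she computed on certain automorphisms of curves in order to find new elements of $K_1(\mathrm{Var}_k)$. We use the same invariant as an obstruction to tame approximation. It is the only obstruction, and it can be computed.

\begin{maintheorem}[Theorem~\ref{thm:psi}]\label{main:psi}
Let $q$ be odd and $g\in\GA_n(\FF_q)$. Then $\psi[\A^n,g]$ depends only on the class of the Jacobian determinant of $g$ modulo squares, and vanishes exactly when this class is trivial.
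\end{maintheorem}

\begin{maintheorem}[Corollary~\ref{cor:dense}]\label{main:dense}
Let $q$ be odd. For all $n$ and $m$, every $g\in\GA_n(\FF_q)$ agrees on $\FF_{q^m}^n$ with an element of $\TA_n(\FF_q)$. For $n\geq3$ the group $\pi_m\GA_n(\FF_q)$ has index $\frac12\prod_{d\mid m}(2d)$ in the group of all permutations of $\FF_{q^m}^n$ commuting with Frobenius.
\end{maintheorem}

\begin{remark*}
We do not settle the question in characteristic $2$. There our arguments show that the odd-primary part of $\psi[\A^n,g]$ vanishes, but they say nothing about the $2$-primary part.
\end{remark*}

The computations in \cite{Z} concern automorphisms of finite order, where $\psi$ can be found by counting points. A general polynomial automorphism has infinite order and need not extend to any compactification, so we use the cut-and-paste nature of $\psi$ instead. We cut out the finitely many points of interest and show that the cohomology of what remains carries a canonical ``orientation,'' which every automorphism must preserve. Away from the characteristic $p$ this is done in \'etale cohomology, and proves that $\psi$ is constant in families over $\A^1$. At $p$ it is done in Monsky--Washnitzer cohomology, and proves a reciprocity law for Hilbert symbols. Neither argument uses resolution of singularities.

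Several of the ideas have earlier sources. In symbolic dynamics $s_d$ and $t_d$ are the sign and gyration numbers of Boyle and Krieger \cite{BK}. The theorem of Kim, Roush and Wagoner \cite{KRW} constraining them for shifts of finite type was our model, and Wagoner \cite{Wag} brought $K_2$ into that subject. Hilbert symbols of Frobenius and an automorphism acting on cohomology were used by Campbell, Wolfson and Zakharevich \cite{CWZ}. Proving a trace formula by first treating affine varieties without points is the method of Monsky \cite{Mon}, and later of Anderson \cite{And} and Taelman \cite{Tae}; we carry it out one degree higher in $K$-theory.

\subsection*{Organization}
The applications come first, and rely on two structural theorems whose proofs are postponed. Section~\ref{sec:review} defines $\psi$ and states these theorems. Section~\ref{sec:ex} contains the examples to which they are applied. Section~\ref{sec:tame} shows that $\psi$ is the only obstruction to tame approximation, and Section~\ref{sec:main} proves Theorems~\ref{main:psi} and~\ref{main:dense}. Section~\ref{sec:ell} proves the first structural theorem. Sections~\ref{sec:symbols} and~\ref{sec:operators} develop the $p$-adic tools for the second, which is proved in Section~\ref{sec:rec}.

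\section{A short review of the derived zeta function}\label{sec:review}

Throughout, $k=\FF_q$ has characteristic $p$, and $F$ is the $q$-power Frobenius. We only need the following concrete description of $\psi$.

\begin{definition}
Let a finite group $G$ act freely on a finite set $S$, and let $g$ be an equivariant permutation of $S$. Choose representatives $y_i$ for the orbits and write $gy_i=\gamma_iy_{j(i)}$. The \emph{twist} $\tw(S,g)\in G^{\mathrm{ab}}$ is the class of $\prod_i\gamma_i$. It is independent of the representatives and is a homomorphism in $g$.
\end{definition}

\begin{definition}
Let $S_d\subset\bar k^n$ be the set of points of degree exactly $d$ over $k$, on which $\Z/d$ acts freely through $F$. For an $F$-equivariant permutation $g$ of $S_d$, let $s_d(g)\in\Z/2$ be the parity of the induced permutation of $S_d/F$, and let $t_d(g)=\tw(S_d,g)\in\Z/d$. Put $\psi_d=(s_d,t_d)$. For an $F$-equivariant permutation $g$ of $\bar k^n$ put $\psi(g)=(\psi_d(g))_{d\geq1}$.
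\end{definition}

In \cite{Z} these are called the \emph{external} and \emph{internal} coordinates. The equivariant permutations of $S_d$ form a wreath product $\Z/d\wr\mathrm{Sym}(S_d/F)$. The kernel of $\psi_d$ is an extension of the alternating group by the group of rotations of the orbits with sum zero.

\begin{definition}
An equivariant automorphism $g$ of a $G$-variety $Y$ is \emph{isotopic to the identity} if there is an equivariant automorphism of $Y\times\A^1$ over $\A^1$ which restricts to the identity over $0$ and to $g$ over $1$.
\end{definition}

The two structural theorems are as follows.

\begin{theorem}[Section~\ref{sec:ell}]\label{thm:ell}
Let $Y$ be a quasi-projective $k$-variety with a free action of a finite group $G$, and let $g$ be an equivariant automorphism which is isotopic to the identity. Then the order of $\tw(Y(k),g)$ is a power of $p$.
\end{theorem}

\begin{theorem}[Section~\ref{sec:rec}]\label{thm:rec}
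Let $p$ be odd and let $\nu>1$ be a power of $p$. Let $L$ be a finite extension of $W(k)[1/p]$ containing the $\nu$-th roots of unity, with Hilbert symbol $(\,\cdot\,,\cdot\,)_\nu$. For every $g\in\GA_n(k)$ and every $\tau\in L$ with $0<|\tau|<1$,
\[
\prod_{d\geq1}(1-\tau^d,\tau)_\nu^{\,t_d(g)}=1.
\]
\end{theorem}

Each factor is well defined because $(1-\tau^d,\tau^d)_\nu=1$. Almost all factors are trivial because $1-\tau^d$ is a $\nu$-th power for large $d$.

\section{Examples}\label{sec:ex}

\begin{example}[Scalings]\label{ex:scale}
For $\lambda\in k^\times$ let $h_\lambda$ multiply the first coordinate by $\lambda$. Inverting the first coordinate where it is nonzero is an $F$-equivariant permutation of $\bar k^n$ which conjugates $h_\lambda$ to $h_\lambda^{-1}$. Hence $\psi(h_{\lambda^2})=2\psi(h_\lambda)=0$. If $q$ is odd and $\lambda$ generates $k^\times$, then $h_\lambda$ acts on $k^n$ as a product of $q^{n-1}$ cycles of length $q-1$, so $s_1(h_\lambda)\neq0$. Thus, for odd $q$, $\psi(h_\lambda)=0$ exactly when $\lambda$ is a square.
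\end{example}

\begin{example}[Jacobian one]\label{ex:isotopy}
Every $g\in\GA_n(k)$ with $\Jac g=1$ is isotopic to the identity. Indeed, $g$ is a product of a translation, some transvections, and an automorphism $g'$ which fixes the origin and has derivative $1$ there. Translations and transvections lie in one-parameter groups. For $g'$ use the family $t^{-1}g'(tx)$, which is polynomial in $t$ and has inverse $t^{-1}g'^{-1}(tx)$.
\end{example}

\begin{example}[Configurations]\label{ex:conf}
The group $\Z/d=\mathrm{Gal}(\FF_{q^d}/k)$ acts on the Weil restriction $\Res_{\FF_{q^d}/k}\A^n$. Let $X_d$ be the open subvariety on which it acts freely. Then $X_d(k)=S_d$, so $\tw(X_d(k),g)=t_d(g)$.

Let $Y_d\subset X_d\times X_d$ consist of the pairs of points in different orbits. The group $\Z/d\wr\Z/2$ acts freely on $Y_d$, and its orbits on $Y_d(k)$ are the two-element subsets of $S_d/F$. Order $S_d/F$ and choose increasing pairs as representatives. The image of $\tw(Y_d(k),g)$ in the quotient $\Z/2$ then counts the inversions of $g$ on $S_d/F$, so it is $s_d(g)$.

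Both constructions are functorial for automorphisms of $\A^n$ over any base, so they preserve isotopies.
\end{example}

\section{Detecting tame permutations}\label{sec:tame}

The next proposition is close to results of Maubach and Rauf \cite{MR} on the orbits of a fixed size. We give a direct proof of the form we need. It holds for all $q$.

\begin{proposition}\label{prop:tame}
Let $n\geq3$. An $F$-equivariant permutation $g$ of $\FF_{q^m}^n$ with $\psi_d(g)=0$ for all $d\mid m$ is induced by a product of elementary automorphisms.
\end{proposition}

\begin{proof}
Let $T$ be the group of permutations of $\FF_{q^m}^n$ generated by elementary automorphisms. By the Chinese remainder theorem, every $F$-equivariant function $\FF_{q^m}^{n-1}\to\FF_{q^m}$ is given by a polynomial over $k$. Fix $d\mid m$. It suffices to show that $T$ contains every element of $\ker\psi_d$, extended by the identity outside $S_d$.

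Call a set $H_{i,a}=\{x\in\FF_{q^d}^n: x_i=a\}$ a \emph{slice} if $k(a)=\FF_{q^d}$. The $d$ conjugates of a slice are disjoint subsets of $S_d$. A permutation of a slice therefore extends to an equivariant permutation which is trivial outside these conjugates. We claim that $\Alt(H_{i,a})\subset T$.

Take $P\in H_{i,a}$, distinct indices $j,l\neq i$, and $b,c\in\FF_{q^d}^\times$. Some $\alpha\in T$ translates the line $P+\FF_{q^m}e_j$ by $be_j$, does the conjugate thing on the conjugate lines, and fixes all other points. Define $\beta$ likewise using $ce_l$. The supports of $\alpha$ and $\beta$ meet only in the orbit of $P$. Their commutator is thus the extension of a $3$-cycle on $\{P,P+be_j,P+ce_l\}$. A transitive group generated by $3$-cycles is alternating, and the claim follows.

Let $N$ be the normal closure in $T$ of the groups $\Alt(H_{i,a})$. It is trivial outside $S_d$, and acts on $S_d/F$ through a group generated by $3$-cycles. We show that this action is transitive. Slices in different directions meet, so the images of all slices lie in one $N$-orbit $B$. The group $T$ permutes the $N$-orbits, and each elementary automorphism preserves some slice, so $T$ preserves $B$. It remains to move an arbitrary $x\in S_d$ into a slice.

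Let $k(x_2,\dots,x_n)=\FF_{q^e}$. We may add any $c\in\FF_{q^e}$ to $x_1$. For a prime $r\mid d$, the set of $c$ with $x_1+c\in\FF_{q^{d/r}}$ is empty if $e\mid d/r$; otherwise $r\mid e$, and the set is empty or a coset of $\FF_{q^{e/r}}$. Since $\sum_{r\mid e}q^{e/r}<q^e$, some $x_1+c$ generates $\FF_{q^d}$. Hence $N$ surjects onto $\Alt(S_d/F)$.

Finally, suppose that $d>1$ and $k(a)=\FF_{q^d}$. Consider
\[
P=(0,a,a,0,\dots,0),\qquad Q=(1,a,a,0,\dots,0),\qquad R=(0,F^{-1}a,a,0,\dots,0).
\]
Then $P,Q,R\in H_{3,a}$ and $P,Q,FR\in H_{2,a}$. The element $(P\;Q\;R)^{-1}(P\;Q\;FR)$ of $N$ rotates the orbit of $Q$ by $1$, rotates that of $R$ by $-1$, and fixes everything else. Since $\Alt(S_d/F)$ is $2$-transitive, its conjugates generate all rotations with sum zero.
\end{proof}

\section{The derived zeta function of a polynomial automorphism}\label{sec:main}

We first extract the individual internal coordinates from the reciprocity law.

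\begin{proposition}\label{prop:ppart}
Let $p$ be odd and $g\in\GA_n(k)$. Then the $p$-primary part of $t_d(g)$ vanishes for every $d$.
\end{proposition}

\begin{proof}
Represent each $t_d(g)$ by an integer $t_d$. Call $d$ \emph{bad} if $\ord_pt_d<\ord_pd$, and suppose that bad integers exist. Let $a$ be the least value of $\ord_pt_d$ among them, and let $d_0$ be the least bad integer at which it is attained. Put $\nu=p^{a+1}$, so that $\nu\mid d_0$. We may therefore choose a field $L$ as in Theorem~\ref{thm:rec} with absolute ramification index $d_0(p-1)/p$. After an unramified extension we may also assume that its residue field $\kappa$ is spanned over $\FF_p$ by $d_0$-th powers.

Let $\OO$ be the ring of integers and $\pi$ a uniformizer. By the structure of the unit filtration \cite[I.5]{FV}, every element of $1+\pi^{d_0+1}\OO$ is a $p$-th power, and $1-c\pi^{d_0}$ is a $p$-th power exactly when the residue of $c$ lies in a certain $\FF_p$-hyperplane of $\kappa$. For other $c$ its $p$-th root generates the unramified extension of degree $p$, from which no uniformizer is a norm. By our choice of $\kappa$ there is thus a uniformizer $\tau$ with $(1-\tau^{d_0},\tau)_p\neq1$.

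Apply Theorem~\ref{thm:rec} to this $\tau$. The factors for which $d$ is not bad are trivial. For bad $d$ the factor is $(1-\tau^d,\tau)_p^{t_d/p^a}$. It is trivial for $d<d_0$ because $p$ divides the exponent, and for $d>d_0$ because $1-\tau^d$ is a $p$-th power. For $d=d_0$ it is nontrivial, a contradiction.
\end{proof}

\begin{theorem}\label{thm:psi}
Let $q$ be odd and $g\in\GA_n(k)$. Then $\psi(g)=\psi(h_{\Jac g})$. In particular, $\psi$ induces an isomorphism from $k^\times/k^{\times2}$ onto $\psi(\GA_n(k))$, and this group is detected by $s_1$.
\end{theorem}

\begin{proof}
By Example~\ref{ex:scale} it suffices to show that $\psi(g)=0$ when $\Jac g=1$. Such a $g$ is isotopic to the identity by Example~\ref{ex:isotopy}. Theorem~\ref{thm:ell}, applied to the varieties of Example~\ref{ex:conf}, shows that $s_d(g)$ and $t_d(g)$ have $p$-power order. So $s_d(g)=0$ because $p$ is odd, and $t_d(g)=0$ by Proposition~\ref{prop:ppart}.
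\end{proof}

\begin{corollary}\label{cor:dense}
Let $q$ be odd. Then $\pi_m\GA_n(k)=\pi_m\TA_n(k)$ for all $m$ and $n$. For $n\geq3$ this group consists of the $F$-equivariant permutations $g$ of $\FF_{q^m}^n$ for which there is a $\lambda\in k^\times$ with $\psi_d(g)=\psi_d(h_\lambda)$ for all $d\mid m$. Its index among all equivariant permutations is $\frac12\prod_{d\mid m}(2d)$.
\end{corollary}

\begin{proof}
For $n\leq2$ all automorphisms are tame. For $n\geq3$ the group described contains $\pi_m\GA_n(k)$ by Theorem~\ref{thm:psi}, and is contained in $\pi_m\TA_n(k)$ by Proposition~\ref{prop:tame}. It is the preimage of a subgroup of order $2$ under the surjection $(\psi_d)_{d\mid m}$.
\end{proof}

\section{Isotopy invariance away from the characteristic}\label{sec:ell}

In this section we prove Theorem~\ref{thm:ell}. Fix a prime $\ell\neq p$ and a surjection $\chi\colon G\to C=\Z/\ell^r$. We must show that $\chi(\tw(Y(k),g))=0$.

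We regard a finite \'etale group scheme over $k$ as a finite group $H$ with a Frobenius automorphism $\varphi$. Let $\mathcal P(H)$ be the stable category of perfect complexes of $\Z_\ell[H]$-modules equipped with a $\varphi$-semilinear endomorphism. If $H$ acts freely on a quasi-projective variety $Z$, then $R\Gamma_c(Z_{\bar k},\Z_\ell)$ with its Frobenius is an object $R\Gamma_c(Z)$ of $\mathcal P(H)$. An invariant closed subvariety gives a cofiber sequence, and dividing $Z$ by a normal subgroup scheme corresponds to extension of scalars \cite[Rapport, \S4]{SGA}.

The twisted Dennis trace \cite{CLMPZ} is a map of spectra, natural in $H$,
\[
K(\mathcal P(H))\longrightarrow\HH(\Z_\ell[H];\Z_\ell[H]_\varphi)\simeq C_*(H\mmod H;\Z_\ell).
\]
Here $H\mmod H$ is the groupoid of the action $x\cdot h=xh\varphi(x)^{-1}$. On $\pi_0$ this map takes the trace of the endomorphism, as a linear combination of twisted conjugacy classes. The coefficient of the class of $h$, multiplied by the order of its stabilizer, is the ordinary trace over $\Z_\ell$ of the endomorphism twisted by $h$. The Grothendieck trace formula therefore gives:
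\begin{itemize}
\item[($*$)] if the $h$-twisted Frobenius has no fixed points on $Z$, then the class of $h$ has coefficient $0$ in the trace of $R\Gamma_c(Z)$.
\end{itemize}

Let $c$ be the $C$-valued $1$-cocycle on $G\mmod G$ which equals $\chi$ on the automorphisms of the object $1$ and vanishes on all other arrows. Composing with the trace gives a map $K(\mathcal P(G))\to\Sigma HC$. This assigns a $C$-torsor to each object, additively in cofiber sequences. It factors through reduction of coefficients modulo $\ell^r$. Write $\T(Y)$ for the torsor assigned to $R\Gamma_c(Y)$.

\begin{lemma}\label{lem:lift}
There is a finite \'etale central extension $\tilde G\to G$ over $k$ such that
\begin{enumerate}
\item the pullback of $c$ is the coboundary of a function $\lambda\colon\tilde G\to C$ supported on $\ker(\tilde G\to G)$;
\item every $G$-torsor over a field containing $k$ lifts to a $\tilde G$-torsor.
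\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite extension $k'/k$ and an embedding $C\subset k'^\times$. Then $C$ is a constant subgroup of the torus $D=\Res_{k'/k}\mathbb G_m$. Choose a power $N$ of $\ell$ which kills the $\ell$-primary part of $D(k)$. Let $\tilde C\subset D$ be the preimage of $C$ under the $N$-th power map, and put $\tilde G=G\times_C\tilde C$.

The objects of $\tilde G\mmod\tilde G$ lying over $1$ are central elements, so their automorphisms are the elements of $\tilde G(k)$. By the choice of $N$ these map to zero in $C$. The pullback of $c$ therefore vanishes on all automorphism groups, which gives (1).

By Hilbert's Theorem 90, every $C$-torsor over a field is the fiber of $D\to D/C$ over a rational point. Its preimage under the $N$-th power map is a lift to $\tilde C$. This gives (2).
\end{proof}

\begin{lemma}\label{lem:nopoints}
If $Y(k)=\emptyset$, then every equivariant automorphism of $Y$ acts trivially on $\T(Y)$.
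\end{lemma}

\begin{proof}
We construct a canonical element of $\T(Y)$. By Lemma~\ref{lem:lift}(2) and spreading out, $Y$ has an invariant stratification such that each torsor $Y_i\to Y_i/G$ lifts to a $\tilde G$-torsor $\tilde Y_i$. The function $\lambda$ is a null-homotopy of the composite $K(\mathcal P(\tilde G))\to K(\mathcal P(G))\to\Sigma HC$. Evaluating it on the objects $R\Gamma_c(\tilde Y_i)$ gives an element of $\bigotimes_i\T(Y_i)\cong\T(Y)$. By additivity this element is unchanged if the stratification is refined and the lifts are restricted.

It remains to compare two lifts over the same stratum $Y_i$. Their fiber product $Z$ over $Y_i$ is a torsor under $H=\tilde G\times_G\tilde G$. The two pullbacks $\lambda_1,\lambda_2$ of $\lambda$ to $H$ have the same coboundary. Thus $\lambda_1-\lambda_2$ is a twisted class function, and the two elements of $\T(Y_i)$ differ by its value on the trace of $R\Gamma_c(Z)$. This function is supported on $\ker(H\to G)$. For $h$ in that kernel, a fixed point of the $h$-twisted Frobenius on $Z$ would map to a point of $Y(k)$. The difference therefore vanishes by ($*$).
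\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ell}]
The finite set $Y(k)$ is a closed subvariety stable under $G$ and $g$. By additivity and Lemma~\ref{lem:nopoints}, $g$ acts on $\T(Y)$ and on $\T(Y(k))$ by the same element of $C$. Now $R\Gamma_c(Y(k))$ is a free $\Z_\ell[G]$-module on which Frobenius is the identity and $g$ is a monomial matrix. The Dennis trace of this matrix pairs with $c$ to give $\pm\chi(\tw(Y(k),g))$.

On the other hand, let $P=R\Gamma_c(Y_{\bar k},\Z/\ell^r)$, viewed as a complex of sheaves of $\Z/\ell^r[G]$-modules on $\operatorname{Spec}k$. An isotopy gives an endomorphism of the pullback of $P$ to $\A^1_k$. Since $\ell\neq p$, this pullback functor is fully faithful on derived categories. The restrictions of the endomorphism to $0$ and $1$ are therefore equal. So $g$ is homotopic to the identity on $P$, compatibly with Frobenius, and acts trivially on $\T(Y)$.
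\end{proof}

\section{Technical preliminaries on Hilbert symbols}\label{sec:symbols}

From now on $p$ is odd and $\nu,L,\tau$ are as in Theorem~\ref{thm:rec}. Let $\OO$, $\pi$ and $\kappa$ be the ring of integers, a uniformizer and the residue field of $L$, and let $\mu$ be the group of $\nu$-th roots of unity.

For a Banach space $E$ over $L$, let $\GL_c(E)$ be the group of invertible operators $u$ such that $u-1$ is compact, that is, a norm limit of operators of finite rank. We use Serre's theory of such operators, and the fact that closed subspaces of $E$ are complemented \cite{Ser}. The following proposition extends the classical metaplectic cover to $\GL_c(E)$.

\begin{proposition}\label{prop:meta}
There are a constant $0<\delta<1$ and central extensions of the groups $\GL_c(E)$ by $\mu$, functorial for isomorphisms, whose fibers $\T(E,u)$ have the following properties.
\begin{enumerate}
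\item If $u$ preserves a closed subspace $E'$, then $\T(E,u)\cong\T(E',u)\otimes\T(E/E',u)$. These isomorphisms are multiplicative in $u$ and satisfy the associativity and commutativity axioms of a determinant functor.
\item If $u-1$ has spectral radius at most $\delta$, then $v=\exp(\nu^{-1}\log u)$ converges. Let $\sigma(u)\in\T(E,u)$ be the $\nu$-th power of any lift of $v$. For every norm defining the topology of $E$, $\sigma$ is a homomorphism on the group $\{\|u-1\|\leq\delta\}$.
\item Let $E$ be a finite free module over a finite \'etale $L$-algebra $\Lambda$, let $u\in\Lambda^\times$, and let $g$ be a $\Lambda$-linear automorphism. Up to a universal sign, $g$ acts on $\T(E,u)$ by the Hilbert symbol of the transfer to $K_2(L)$ of $\{u,\det_\Lambda g\}$.
\end{enumerate}
\end{proposition}

Note that $\sigma$ is automatically compatible with isomorphisms and with (1).

\begin{proof}
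Since $p$ is odd, a $p$-local spectrum with homotopy in degrees $0,1,2$ splits into Eilenberg--Mac Lane spectra. For a commutative local ring $R$ there is therefore a natural exact sequence
\[
0\to\operatorname{Ext}(R^\times,\mu)\to[K(R),\Sigma^2H\mu]\to\operatorname{Hom}(K_2(R),\mu)\to0.
\]
Choose a map $K(L)\to\Sigma^2H\mu$ inducing the Hilbert symbol. Restricting it to the spaces $B\GL(E)$ gives central extensions satisfying (1) and (3) for finite-dimensional $E$.

For large $c$ the Hilbert symbol on $K_2(\OO)$ factors through $K_2(\OO/\pi^c)$ \cite{DS}. Moreover $\operatorname{Ext}((\OO/\pi^c)^\times,\mu)\to\operatorname{Ext}(\OO^\times,\mu)$ is onto for large $c$, because $\OO^\times$ is the product of a finite group and a torsion-free one. So the restriction of our map to $K(\OO)$ factors through $K(\OO/\pi^c)$ for some $c$, which we take with $|\pi^c|\leq|p|$. The extension therefore splits over $1+\pi^c\Mat_r(\OO)$ for every $r$.

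Put $\delta=|\nu\pi^c|$. If $\|u-1\|\leq\delta$, then $v$ lies in this congruence subgroup with respect to a basis of the unit ball. Any splitting sends $u=v^\nu$ to $\sigma(u)$, and (2) follows in finite dimensions.

For general $E$, first suppose that $u-1$ has finite rank. Put $\T(E,u)=\T(V,u)$, where $V$ is any finite-dimensional subspace containing the image of $u-1$. This defines a central extension of a dense subgroup of $\GL_c(E)$. Since $\sigma$ commutes with conjugation by bounded automorphisms, the images under $\sigma$ of small balls define a group topology on the extension, independent of the norm. Its two-sided completion is a central extension of $\GL_c(E)$ by $\mu$. Properties (1) and (2) extend by continuity; for (1), a complement of $E'$ provides finite rank approximations preserving $E'$.
\end{proof}

For $u\in\GL_c(E)$ there is a Riesz decomposition $E=E^{>}\oplus E^{\leq}$. Here $E^>$ is the finite-dimensional part on which the eigenvalues of $u-1$ have absolute value greater than $\delta$, and $u-1$ has spectral radius at most $\delta$ on $E^\leq$. Using $\sigma$ on $E^\leq$ gives an isomorphism
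\begin{equation}\label{eq:spectral}
\T(E,u)\cong\T(E^>,u),
\end{equation}
compatible with exact sequences. It allows us to compare different Banach spaces.

\begin{lemma}\label{lem:change}
Let $i\colon E\to E'$ be a bounded injection. Let a group $\Gamma$ act compatibly on both spaces, in such a way that each $\gamma-1$ is induced by a compact operator $B\colon E'\to E$. Then $i$ identifies $E^>$ with $E'^{>}$ for each $\gamma$, and the resulting bijections $\T(E,\gamma)\cong\T(E',\gamma)$ form an isomorphism of central extensions of $\Gamma$.
\end{lemma}

\begin{proof}
The first claim holds because $\gamma-1$ is $Bi$ on $E$ and $iB$ on $E'$. Let $\gamma$ act on $E\oplus E'$ by $(x,y)\mapsto(x+B(ix+y),y)$. The subspace $E\oplus0$ carries the given action on $E$, and the action on the quotient is trivial. The action on the subspace $\{y=-ix\}$ is trivial, and the quotient is $E'$. Applying Proposition~\ref{prop:meta}(1) twice gives an isomorphism of central extensions.

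For a given $\gamma$ this construction respects the Riesz decomposition. On $E^>\oplus E'^>$ the two subspaces are complementary, so it gives the map induced by $i$. On the remaining part it preserves $\sigma$, because it applies to the root $v$ as well. Thus it agrees with the bijection coming from \eqref{eq:spectral}.
\end{proof}

\section{Overconvergent operators without fixed points}\label{sec:operators}

Write $W=W(k)$. For a principal open subset $V$ of $\A^n_k$, let $A_V^\dagger$ be the weak completion of the corresponding localization of $W[x_1,\dots,x_n]$, and put $A_V=A_V^\dagger\otimes_W\OO$. See \cite{MWa,vdP} for these rings.

A \emph{weighted presentation} is a surjection $W[z_1,\dots,z_r]^\dagger\to A_V^\dagger$ together with positive rational weights $w_i$. For rational $\epsilon>0$ let $A_\epsilon\subset A_V\otimes L$ be the image of the Tate algebra of the polydisc $|z_i|\leq p^{\epsilon w_i}$, with the quotient norm. These Banach algebras exhaust $A_V\otimes L$, and decreasing all the radii gives a compact inclusion. For each $a\in A_V$ there is a $D$ such that
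\begin{equation}\label{eq:growth}
\|a\|_\epsilon\leq p^{D\epsilon}\qquad\text{for all small }\epsilon.
\end{equation}
A basis of a finite free $A_V$-module $E$ gives Banach spaces $E_\epsilon$, which we call \emph{models} of $E$.

\begin{definition}
An $\OO$-linear operator on $E$ is \emph{moderate} if, for every weighted presentation, it maps $E_\epsilon$ boundedly to $E_\epsilon$ for small $\epsilon$, with norms whose upper limit as $\epsilon\to0$ is at most $1$. It is \emph{contracting} if the same holds with target $E_{2\epsilon}$.
\end{definition}

By \eqref{eq:growth}, $A_V$-linear operators are moderate. So is the de Rham differential, since derivations lift to any presentation. Contracting operators are moderate, are compact on the models, and form an ideal among the moderate operators.

\begin{example}\label{ex:dwork}
Let $\phi$ be a $W$-linear lift of Frobenius to $A_V^\dagger$. An $\OO$-linear operator $\Theta$ with $\Theta(\phi(a)e)=a\Theta(e)$ is contracting; this is the usual estimate for Dwork operators \cite{Mon}. Indeed, lift $\phi$ to the presentation, so that $\phi(z_i)=z_i^q+\pi h_i$. For small $\epsilon$ we have $\|\pi h_i\|_\epsilon<1$. The map $(f_\alpha)\mapsto\sum_{0\leq\alpha_i<q}z^\alpha\phi(f_\alpha)$, from Tate algebras of parameter $q\epsilon$ to the one of parameter $\epsilon$, then differs from an isometric isomorphism by an operator of norm less than $1$. It is therefore itself an isometric isomorphism. For a basis vector $e$,
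\[
\Theta\Big(\sum_\alpha z^\alpha\phi(f_\alpha)e\Big)=\sum_\alpha f_\alpha\Theta(z^\alpha e),
\]
and \eqref{eq:growth} applies to the finitely many elements $\Theta(z^\alpha e)$. The same estimate works over $\OO$ and with an extra variable fixed by $\phi$, whose radius is then left unchanged.
\end{example}

Fix $\rho>1$ and an integer $M$ with $(\rho|\tau|)^M\leq\delta$, and fix an integer $J\geq6M$. The next definition abstracts the absence of points of degree at most $J$.

\begin{definition}
A torsion-free graded $\OO$-algebra $R=\bigoplus_{j\geq0}R_j$ is \emph{admissible} if there is an element $b\in R_0$ such that
\begin{enumerate}
\item $br\equiv rb^{q^j}\pmod{\pi R}$ for all $j\geq0$ and $r\in R_j$, and
\item $b^{q^j}-b$ is invertible in $R_0/\pi$ for $1\leq j\leq J$.
\end{enumerate}
A \emph{representation} of $R$ is an action on a finite free $A_V$-module, for some $V$, in which $R_0$ acts by moderate operators and $R_+=\bigoplus_{j>0}R_j$ by contracting ones. Write $\bar R=R/R_{\geq M}$.
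\end{definition}

Below, $\Mat$, $\GL$ and $\EL$ denote stable matrices, invertible matrices and the elementary subgroup.

\begin{lemma}\label{lem:K}
Let $R$ be admissible. Every $\EL(R_0)$-equivariant central extension of the group $N=1+\Mat(\bar R_+)$ by $\mu$, with trivial action on $\mu$, has a unique equivariant splitting.
\end{lemma}

\begin{proof}
We first show that the relative groups $K_1(\bar R,\bar R_+)$ and $K_2(\bar R,\bar R_+)$ are uniquely $p$-divisible.

Put $S=\bar R/\pi$. Its Hochschild complex over $\kappa$ is graded by weight. By the derived bar construction relative to $S_0$, the part of weight $j$ is the realization of a simplicial object whose terms are sums of complexes
\[
\HH\big(S_0;\,S_{j_0}\otimes^{\mathbf L}_{S_0}\cdots\otimes^{\mathbf L}_{S_0}S_{j_s}\big),\qquad j_0+\dots+j_s=j.
\]
The element $b$ is central in $S_0$. On each homology group of the coefficient complex, left multiplication by $b$ equals right multiplication by $b^{q^j}$. But the left and right actions of a central element agree on Hochschild homology, so $b^{q^j}-b$ acts as zero there. Hence the weights $1\leq j\leq J$ are acyclic. A Hochschild chain of degree $i$ has weight less than $(i+1)M$, so the weights $j>J$ contribute nothing in degrees at most $5$. Thus the relative Hochschild homology of $(S,S_+)$ vanishes in these degrees.

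This relative complex is obtained from the connective $\THH(\OO)$-module $\THH(\bar R,\bar R_+)$ by base change along $\THH(\OO)\to\kappa$. The lowest nonzero homotopy group of $\THH(\bar R,\bar R_+)/p$ is killed by a power of $\pi$, and so survives this base change. Hence $\THH(\bar R,\bar R_+)/p$ has no homotopy in degrees at most $5$, and $\mathrm{TC}(\bar R,\bar R_+)/p$ has none in degrees at most $3$. By McCarthy's theorem \cite{McC}, relative $K$-theory and relative $\mathrm{TC}$ agree modulo $p$ for nilpotent ideals. This proves the divisibility.

Now let $G=N\rtimes\EL(R_0)\subset\GL(\bar R)$. It is an extension of $K_1(\bar R,\bar R_+)$ by the perfect group $\EL(\bar R)$. The Hochschild--Serre spectral sequence shows that $H^1(G,\mu)=0$ and that $H^2(G,\mu)$ injects into
\[
H^2(\EL(\bar R),\mu)=\operatorname{Hom}(K_2(\bar R),\mu)=\operatorname{Hom}(K_2(R_0),\mu)=H^2(\EL(R_0),\mu).
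\]
An equivariant extension $\tilde N$ gives an extension $\tilde N\rtimes\EL(R_0)$ of $G$ which splits over $\EL(R_0)$. It therefore splits over $G$, and does so uniquely. Since $\EL(R_0)$ is perfect, splittings over $G$ are the same as equivariant splittings over $N$.
\end{proof}

Let $\Gamma(R)$ be the subgroup of $\GL(\prod_jR_j)$ generated by $1+\Mat(R_+)$. It is normalized by $\EL(R_0)$ and surjects onto $N$. Given a representation $E$, we let $\gamma=\sum_jB_j\in\Gamma(R)$ act on a finite sum of copies of $E_\epsilon$ by $\sum_j\tau^jB_j$. This converges for small $\epsilon$, because the bounds
\begin{equation}\label{eq:bound}
\|B_j\|_\epsilon\leq\rho^j\qquad\text{for all }j
\end{equation}
hold for any finite set of generators once $\epsilon$ is small, and are preserved by products and inverses. The property that $\gamma-1$ maps $E_\epsilon$ boundedly into $E_{2\epsilon}$ is preserved as well. So Proposition~\ref{prop:meta} provides torsors $\T(E_\epsilon,\gamma)$.

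\begin{proposition}\label{prop:orient}
Let $E$ be a representation of an admissible algebra $R$. The torsors $\T(E_\epsilon,\gamma)$ are canonically independent of the model, and form a central extension of $\Gamma(R)$. This extension has a unique $\EL(R_0)$-equivariant splitting $\gamma\mapsto o(\gamma)$ which agrees with $\sigma$ on the kernel of $\Gamma(R)\to N$. Moreover:
\begin{enumerate}
\item $o$ is unchanged by restriction along a graded homomorphism of admissible algebras;
\item if $\gamma$ is a block triangular matrix in $1+\Mat(R_+)$, then $o(\gamma)$ is the tensor product of the values of $o$ on the diagonal blocks.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix finitely many elements of $\Gamma(R)$. For small $\epsilon$, any two models are joined by a finite chain of two kinds of moves. The first adjoins a redundant generator of large weight, which by \eqref{eq:growth} changes nothing. The second multiplies each of the numbers $\epsilon w_i$ by a factor in $[1,2)$, and here Lemma~\ref{lem:change} applies. So neither the subspace $E_\epsilon^>$ nor the group law transported by \eqref{eq:spectral} depends on the model.

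If $\gamma$ is in the kernel of $\Gamma(R)\to N$, then $\|\gamma-1\|_\epsilon\leq(\rho|\tau|)^M\leq\delta$ by \eqref{eq:bound}. Thus $\sigma$ is a conjugation-invariant splitting over this kernel. Dividing by its image gives an equivariant extension of $N$, to which Lemma~\ref{lem:K} applies. This proves existence and uniqueness, and (1) follows from uniqueness.

For (2), multiplicativity and equivariance reduce us to a matrix $e_{12}(B)$ with $B\in R_+$. This is the commutator $[e_{13}(1),e_{32}(B)]$. Both $o$ and the trivialization given by the flag are multiplicative and are equivariant for $e_{13}(1)$. So both send it to the commutator of $e_{13}(1)$ with an arbitrary lift of $e_{32}(B)$.
\end{proof}

\section{The reciprocity law}\label{sec:rec}

Enlarge $J$ so that $1-\tau^d$ is a $\nu$-th power for all $d>J$. Put $Q=q^{J!}$, let $S\subset\A^n$ be the finite subscheme defined by the equations $x_i^Q=x_i$, and let $U=\A^n\smallsetminus S$. Every element of $\GA_n(k)$ preserves $S$ and $U$.

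Call a principal open subset $V\subset U$ \emph{good} if there is an $a\in k[V]$ such that $a^{q^j}-a$ is invertible for $1\leq j\leq J$. Goodness is preserved by intersections and by $\GA_n(k)$. The good sets $\{x_i^Q\neq x_i\}$ cover $U$.

Let $\phi$ be a lift of Frobenius to $W[x_1,\dots,x_n]^\dagger$. It extends uniquely to every $A_V$. Write $\Omega_V^\bullet$ for the de Rham complex of $A_V$. The trace along the finite flat map $\phi$ is an endomorphism $\Theta_\phi$ of $\Omega_V^\bullet$, compatible with restriction, which satisfies
\[
\Theta_\phi(\phi^*\alpha\wedge\omega)=\alpha\wedge\Theta_\phi(\omega)\qquad\text{and}\qquad\Theta_\phi\phi^*=q^n;
\]
see \cite[\S8]{MWa} and \cite[\S3]{vdP}. For good $V$, the twisted polynomial algebra $A_V\langle\Theta\rangle$ with relations $f\Theta=\Theta\phi(f)$ is admissible: take $b$ to be the $p$-th power of a lift of $a$. By Example~\ref{ex:dwork} each $\Omega^i_V$ is a representation of it. Proposition~\ref{prop:orient} therefore gives an element
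\[
o(V,i,\phi)\in\T(\Omega^i_V,1-\tau\Theta_\phi).
\]

Let $\U$ be a finite cover of $U$ by good sets, and let $C(\U)$ be the total complex of the alternating \v Cech complex of $\Omega^\bullet\otimes L$. Its cohomology is the rigid cohomology $H^*(U)$ with coefficients in $L$, functorially \cite[\S1]{Ber}. On cohomology $\Theta_\phi$ induces $\Theta=q^n(F^*)^{-1}$. The finite-dimensional parts in \eqref{eq:spectral} form a subcomplex of $C(\U)$ with cohomology $H^*(U)^>$. A determinant functor identifies a bounded complex with its cohomology, compatibly with filtrations \cite{Knu}. Hence the alternating tensor product of the elements $o(V,i,\phi)$ over the terms of $C(\U)$ defines an element
\[
o(\U,\phi)\in\T(U):=\bigotimes_i\T(H^i(U),1-\tau\Theta)^{(-1)^i}.
\]
We show that it is independent of both choices.

\begin{lemma}\label{lem:cover}
The element $o(\U,\phi)$ does not depend on $\U$.
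\end{lemma}

\begin{proof}
It suffices to add one good set $V=\{h\neq0\}$ to a cover by sets $V_\alpha=\{f_\alpha\neq0\}$. The kernel of $C(\U\cup\{V\})\to C(\U)$ is the augmented \v Cech--de Rham complex of $V$. Filtering it by the degree of forms leaves us with the complexes
\begin{equation}\label{eq:cech}
0\to\Omega^i_V\to\bigoplus_\alpha\Omega^i_{V\cap V_\alpha}\to\bigoplus_{\alpha<\beta}\Omega^i_{V\cap V_\alpha\cap V_\beta}\to\cdots,
\end{equation}
tensored with $L$. We must show that the alternating product of the elements $o$ is the trivialization coming from exactness. All the terms are representations of $R=A_V\langle\Theta\rangle$, and by Proposition~\ref{prop:orient}(1) we may compute each $o$ using $R$.

Lift $h$ and the $f_\alpha$ to polynomials over $W$. Give the generators $x_j$ and $1/h$ weight $1$, and give each $1/f_\alpha$ a large weight $D$. The $f_\alpha$ generate the unit ideal of $A_V$. So by \eqref{eq:growth}, for small $\epsilon$ the affinoid $\{|x_j|\leq p^\epsilon,\ |h|\geq p^{-\epsilon}\}$ is covered by its subdomains $\{|f_\alpha|\geq p^{-D\epsilon}\}$. These affinoids and their intersections are smooth. They are also connected, since the absolute value of a polynomial does not decrease along the standard flow of the Berkovich polydisc to its Gauss point. Their algebras of functions therefore inject into the overconvergent algebras, and are exactly our models. By Tate's acyclicity theorem, the models of \eqref{eq:cech} form an exact complex of Banach spaces.

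Proposition~\ref{prop:meta}(1) now shows that exactness trivializes the alternating product of the central extensions of $\Gamma(R)$, equivariantly and compatibly with $\sigma$. The alternating product of the splittings $o$ does the same. The two agree by the uniqueness in Lemma~\ref{lem:K}.
\end{proof}

\begin{lemma}\label{lem:frob}
The element $o(\U,\phi)$ does not depend on $\phi$.
\end{lemma}

\begin{proof}
Let $\phi'$ be a second lift. We first construct a homotopy between the two traces. For good $V$ put $B=A_V[u]^\dagger$, and define an endomorphism $\Phi$ of $B$ by
\[
\Phi(u)=u,\qquad\Phi(x_j)=\phi(x_j)+\pi u\,\frac{\phi'(x_j)-\phi(x_j)}{p}.
\]
It specializes to $\phi$ at $u=0$ and to $\phi'$ at $u_0=p/\pi$. Since $L$ is ramified, $|u_0^j/j|\leq1$ for all $j\geq1$. Integration from $0$ to $u_0$ is therefore an $A_V$-linear map $I\colon\Omega_B^\bullet\to\Omega_V^{\bullet-1}$ of norm at most $1$ on the models. Let $\Theta_\Phi$ be the trace along $\Phi$, and let $H$ be the restriction of $I\Theta_\Phi$ to $\Omega_V^\bullet$. Then $H$ is compatible with restriction to smaller open sets, and
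\[
\Theta_{\phi'}-\Theta_\phi=dH+Hd.
\]

Next we place all these operators in one admissible algebra. Let $E=\bigoplus_i\Omega^i_V$, and let $R\subset\operatorname{End}_\OO(E)[T]$ be the graded subalgebra with the following generators. In degree $0$ take $d$ and all $A_V$-linear operators. In degree $1$ take the restrictions to $E$ of all composites $\lambda\Xi$, where $\lambda$ is $I$ or evaluation at $0$ or $u_0$, and $\Xi$ is an additive operator on $\bigoplus_i\Omega^i_B$ with $\Xi(\Phi(f)\omega)=f\,\Xi(\omega)$ for all $f\in B$. These composites include $\Theta_\phi$, $\Theta_{\phi'}$ and $H$, and are contracting by Example~\ref{ex:dwork}.

Take $b$ as before. Being a $p$-th power, it commutes with $d$ modulo $\pi R_0$. Writing $\Phi(b)=b^q+\pi f$, we have $b\lambda\Xi=\lambda\Xi b^q+\pi\lambda(\Xi f)$, and $\lambda(\Xi f)$ is again a generator. Thus $R$ is admissible. By Proposition~\ref{prop:orient}(1) we may use it to compute both $o(V,i,\phi)$ and $o(V,i,\phi')$, extending an automorphism of $\Omega_V^i$ to $E$ by the identity.

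Let $Z_V$ be the mapping cylinder of the identity of $\Omega_V^\bullet$. It has an endomorphism with matrix entries among $0$, $\Theta_\phi$, $\Theta_{\phi'}$ and $\pm H$, which restricts to $\Theta_\phi$ on one end and to $\Theta_{\phi'}$ on the other. The \v Cech complex of the $Z_V$ again computes $H^*(U)$, and the splitting $o$ gives a third element of $\T(U)$. We claim that it equals the element given by either end.

The endomorphism of $Z_V$ is block triangular with respect to an end, and the quotient is the cone of an identity map. By Proposition~\ref{prop:orient}(2) and the filtration by \v Cech degree, it suffices to show that $o$ on this cone is the trivialization coming from exactness. Make the elementary change of basis over $R_0$ after which the differential of the cone is the identity from the summand $\Omega_V^{i+1}$ in degree $i$ to the same summand in degree $i+1$. This does not affect $o$, by equivariance. The endomorphism commutes with the differential, so it is now block triangular with equal blocks on each such pair of summands. These blocks cancel by Proposition~\ref{prop:orient}(2), which proves the claim.
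\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Any lift of $g$ to a polynomial map over $W$ is an automorphism $\tilde g$ of $W[x_1,\dots,x_n]^\dagger$, since it is one modulo $p$ \cite[\S3]{MWa}. Transport of structure along $\tilde g$ induces the action of $g$ on $H^*(U)$. It takes $o(\U,\phi)$ to the element attached to the translated cover and the conjugate lift of Frobenius. By Lemmas~\ref{lem:cover} and~\ref{lem:frob} this is the same element. So $g$ acts trivially on $\T(U)$.

We compute this action directly. By the Gysin sequence \cite[\S5]{Ber}, the nonzero cohomology groups of $U$ are $H^0(U)=L$, on which $g$ acts trivially, and
\[
H^{2n-1}(U)\cong H^{2n}_S(\A^n)\cong H^0(S)(-n).
\]
The latter is a permutation representation on $\coprod_{d\mid J!}S_d$, on which $\Theta$ acts as the inverse of Frobenius. The summand belonging to $S_d$ is free over $\Lambda=L[\Theta]/(\Theta^d-1)$, and the determinant of $g^*$ over $\Lambda$ is $\pm\Theta^{-t_d(g)}$. The sign does not contribute, since $\nu$ is odd.

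The Steinberg relation $\{1-\tau\Theta,\tau\Theta\}=1$ gives $\{1-\tau\Theta,\Theta^{-1}\}=\{1-\tau\Theta,\tau\}$. By the projection formula, the transfer of this symbol to $K_2(L)$ is $\{1-\tau^d,\tau\}$. Proposition~\ref{prop:meta}(3) now shows that
\[
\prod_{d\mid J!}(1-\tau^d,\tau)_\nu^{\,t_d(g)}=1.
\]
The omitted factors have $d>J$, and are trivial by the choice of $J$.
\end{proof}

\end{document}
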